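# Uniform Approximation Theorems for Sums of Arbitrary Independent Random Vectors

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1 The approximation problem

Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^d$ with laws $F_1,\dots,F_n$, and let $S$ be their sum. A classical problem is to replace the law of $S$ by an infinitely divisible law, with a known error.

Pósfai's thesis [15] treats a sum with very unequal terms, the coupon collector's waiting time. It uses, among others, Poisson, translated compound Poisson and Poisson–Charlier approximations, and it meets two general obstacles. The Poisson bound for triangular arrays in its Section 5.1 contains $\sum\mathbf P(X_i\ne0)^2$, which may be large although every summand is rarely nonzero. The compound Poisson bound in its Chapter 6, which comes from Barbour and Xia [3], contains the total variation distance between $S$ and $S+1$. This distance is estimated by a coupling adapted to the summands, and in general it is not small.

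We ask what can be proved when nothing is known about the summands.

### 1.2 Uniform limit theorems

Bounds that do not depend on the laws of the summands go back to Kolmogorov [12]; the standard account is [2]. They are known in three situations.

1. **Identically distributed summands.** On the line, Kolmogorov showed that $S$ is within uniform distance $Cn^{-1/5}$ of an infinitely divisible law. Arak [1] improved this to $Cn^{-2/3}$, which is the correct order [2]. Presman [16] obtained $C(d)n^{-1/3}$ for distribution functions on $\mathbb R^d$. There is no uniform theorem in total variation [23].

2. **Rare events.** If $\mathbf P(X_i\neq0)\le p$ for all $i$, the accompanying compound Poisson law approximates the distribution function of $S$ with error $O(p)$. This is due to Zaitsev [20, 22], improving on Le Cam [13]. Götze and Zaitsev [8, 9] extended it to convex polyhedra, with a constant depending on the number of faces. The extension to arbitrary convex sets is posed as a problem at the end of [9].

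3. **Small summands with rare exceptions.** This is the setting of Kolmogorov's second theorem. The optimal bound is known for distribution functions [2, 22] and for polyhedra [10].

### 1.3 Aims of the paper

Our main result assumes only independence. For every $k$, one can keep at most $k$ summands and replace all the others by a single translated compound Poisson vector, so that the probability of every convex set changes by at most
$$C(d)\,k^{-2/3}.$$
The bound depends neither on $n$ nor on the laws, and its order is optimal (Theorems 5.1 and 5.2). Setting aside a few dominant terms is a familiar device for special laws, such as weighted sums of signs [18]. To our knowledge the present statement is new even for $d=1$. For integer valued summands we also give a total variation version with no smoothness condition (Theorem 5.3).

We further solve the Götze–Zaitsev problem for rare events. The error on convex sets is $O(p)$, and Poisson–Charlier expansions hold to every order (Theorem 4.1). Kolmogorov's second theorem for convex sets follows (Corollary 4.1).

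All these results rest on a smoothing inequality, valid for every sum, which takes over the role of the coupling estimate for $S$ and $S+1$. Section 2 collects the tools, Section 3 proves this inequality, and Sections 4 and 5 contain the approximations.

## 2 Methods

### 2.1 Probability metrics and notation

Products of measures are convolutions, $\delta_x$ is a point mass, $1=\delta_0$, and $\bar F$ is the reflection of $F$ in the origin. For a finite signed measure $\mu$, let $\|\mu\|$ be the total variation norm, and put
$$\|\mu\|_{\mathcal C}=\sup_A|\mu(A)|,$$
where $A$ runs over the compact convex sets. By inner regularity, the Borel convex sets give the same supremum. Clearly $\|\mu\mu'\|_{\mathcal C}\le\|\mu\|_{\mathcal C}\|\mu'\|$.

For a finite measure $\Lambda$, let $\mathrm{CP}(\Lambda)=\exp(\Lambda-\|\Lambda\|)$. A *translated compound Poisson law* is a law $\delta_a\mathrm{CP}(\Lambda)$.

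For a compact convex set $K=-K$, put $h_K(\theta)=\max_{x\in K}\theta\cdot x$ and
$$A\ominus K=\{x:x+K\subset A\},\qquad \partial_KA=(A+K)\setminus(A\ominus K).$$
If $H$ and $\Phi$ are laws and $\Phi(K)=1$, then
$$\|(1-\Phi)H\|_{\mathcal C}\le\sup_AH(\partial_KA).\tag{2.1}$$

Throughout, $X_i'$ is an independent copy of $X_i$, and
$$Z_i=X_i-X_i',\qquad \nu_i=F_i\bar F_i,\qquad \nu=\sum_i\nu_i,\qquad F_I=\prod_{i\in I}F_i .$$
Thus $S$ has law $F_{[n]}$. The vector $Y$ has law $\mathrm{CP}(\nu)$. A *$c$-sample* is a random set containing each index independently with probability $c$. Constants $C$ depend only on $d$ and on the fixed parameters of the statement concerned, never on $n$ or the laws.

### 2.2 Auxiliary results

**Le Cam's concentration inequality** ([13]; [14], Chapter III). For a finite measure $\Lambda$ on $\mathbb R$ and $\tau>0$,
$$\sup_x\mathrm{CP}(\Lambda)[x,x+\tau]\le C\Big(\int\min\{1,y^2/\tau^2\}\,\Lambda(dy)\Big)^{-1/2}.\tag{2.2}$$

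**Information.** Let $\varepsilon=(\varepsilon_i)$ be independent fair bits and $T$ a random vector. Pinsker's inequality and the inequality $\sum_i\mathrm I(\varepsilon_i;T)\le \mathrm I(\varepsilon;T)$ for mutual information [6] give
$$\sum_i\big\|\mathcal L(T\mid\varepsilon_i=1)-\mathcal L(T\mid\varepsilon_i=0)\big\|^2\le8\,\mathrm I(\varepsilon;T).\tag{2.3}$$

**Negative association** [11]. Suppose that each index is placed, independently of the others, in at most one of the sets $I_0,\dots,I_m$. For nonnegative decreasing set functions $f_l$,
$$\mathbf E\prod_lf_l(I_l)\le\prod_l\mathbf Ef_l(I_l).\tag{2.4}$$

**Decoupling.** Let $Y_l^{+},Y_l^-$, $1\le l\le g$, be independent, with $Y_l^+$ and $Y_l^-$ equal in law. Applying the Cauchy–Schwarz inequality $g$ times gives
$$\mathbf P\Big(\sum_lY_l^+\in B\Big)^{2^g}\le\mathbf P\Big(\sum_lY_l^{\sigma_l}\in B\text{ for all }\sigma\in\{\pm\}^g\Big).\tag{2.5}$$

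**Sign patterns.** For $z_1,\dots,z_g\in\mathbb R^d$ there are at most $(g+1)^d$ sets of the form $\{l:\theta\cdot z_l>0\}$. This is Sauer's lemma for half-spaces through the origin.

## 3 A smoothing inequality

### 3.1 Preliminaries and results

When summands are replaced one at a time, smoothness is needed for the intermediate laws. Call a product of laws $H=H_1\cdots H_n$ an *$m$-hybrid* if, for all but at most $m$ indices, $H_i\ge\frac1{20}F_iR_i$ for some law $R_i$.

Let $\|\cdot\|_*$ be either of our two norms. A *gauge of size $\ell$* is a bounded, even, subadditive Borel function $\rho\ge0$ on $\mathbb R^d$, with $\rho(0)=0$, such that
$$\int\rho^2\,d\nu=\sum_i\mathbf E\rho(Z_i)^2\le\ell$$
and, for every $m$, every $m$-hybrid $H$, every $j\le m$ and all $x_1,\dots,x_j$,
$$\Big\|H\prod_{l=1}^j(\delta_{x_l}-1)\Big\|_*\le C(d,m)\prod_{l=1}^j\rho(x_l).\tag{3.1}$$

**Theorem 3.1.** *The constants $C(d,m)$ can be chosen so that the following hold.*

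*(a) Every family $F_1,\dots,F_n$ has a gauge of size $1$ for $\|\cdot\|_{\mathcal C}$.*

*(b) Every family on $\mathbb Z^d$ with $\sigma^2=\mathbf E|S-\mathbf ES|^2<\infty$ has a gauge of size $\log(3+\sigma)$ for $\|\cdot\|$.*

Thus a sum need not be smooth under a prescribed shift, but it is always smooth, to every order, under typical shifts made by its own summands.

For the proof we construct boxes $K$ with two properties. The sum rarely falls within $K$ of the boundary of a convex set, and the sum blurred by $K$ carries little information.

Several ingredients have precedents. Triangular functions and the arithmetic structure behind large concentration are due to Arak [2], and the selection of generators in Lemma 3.4 follows Tao and Vu [19]. Zonotopes were used for sets in convex position by Fox, Kwan and Spink [7]. Lemma 3.2 is a sampling argument from linear programming [5], and entropy controls shifts of random walks in [4].

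### 3.2 Proofs

Put $\kappa_1(x)=(1-|x|)_+$, $\kappa_0=\mathbf 1_{\{0\}}$, and $\chi(\theta)=\mathbf E\kappa_1(\theta\cdot Y)$.

**Lemma 3.1.** *For every $N\ge2$ there are a basis $\theta_1,\dots,\theta_d$ and numbers $\tau_l\in\{0,1\}$ such that, with $K=\{x:|\theta_l\cdot x|\le\tau_l\text{ for all }l\}$,*
$$\mathbf E\kappa_{\tau_l}(\theta_l\cdot Y)\ge1/N\quad\text{for all }l,\tag{3.2}$$
$$\chi(\theta)<1/N\quad\text{whenever }h_K(\theta)>2d.\tag{3.3}$$

We call $K$ a *box of level $N$*.

**Proof.** The set $\Theta=\{\chi\ge1/N\}$ is a neighbourhood of $0$. Let $\theta_1,\dots,\theta_a$ be a maximal linearly independent family with $\mathbf P(\theta_l\cdot Y=0)\ge1/N$. Give these vectors $\tau_l=0$, and let $E$ be their common kernel.

We claim that the restrictions to $E$ of the members of $\Theta$ are bounded. Otherwise take $\phi_j\in\Theta$ whose restrictions tend to infinity. Pass to a subsequence for which the subspace $E'=\{y:\sup_j|\phi_j\cdot y|<\infty\}$ has maximal dimension. Then $|\phi_j\cdot y|\to\infty$ for $y\notin E'$, so $\mathbf P(Y\in E')\ge1/N$. Every functional vanishing on $E'$ therefore lies in the span of $\theta_1,\dots,\theta_a$. Hence $E\subset E'$, a contradiction.

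It follows that $|\det(\theta_1,\dots,\theta_d)|$ has a finite positive supremum over $\theta_{a+1},\dots,\theta_d\in\Theta$. Choose these vectors to attain at least half of it, and give them $\tau_l=1$. If $\theta=\sum c_l\theta_l\in\Theta$, Cramer's rule gives $|c_l|\le2$ for $l>a$. Hence $h_K(\theta)\le2d$. ∎

**Lemma 3.2.** *Fix such a box $K$ and $\varepsilon>0$. Call a slab $\{z:|\theta\cdot z|\le1\}$ thin if $h_K(\theta)\ge\varepsilon$. Let $z_0,\dots,z_d$ be random vectors such that the conditional law of each, given the others, gives mass at most $\alpha$ to every thin slab. Then the probability that one thin slab contains all of them is at most $2^d(d+1)\alpha$.*

**Proof.** On this event there is a vertex $w$ of $K$ for which the polyhedron
$$\{\theta:\theta\cdot w\ge\varepsilon,\ |\theta\cdot z_j|\le1\text{ for }0\le j\le d\}$$
is nonempty. Its point $\theta^*$ of least norm is a nonnegative combination of the inward normals of the active constraints. By Carathéodory's theorem, at most $d$ constraints are needed. So for some $j$, the point $\theta^*$ remains the point of least norm when the constraints involving $z_j$ are deleted.

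For fixed $w$ and $j$, the latter point is a measurable function of the other vectors, and it defines a thin slab. This slab contains $z_j$ with probability at most $\alpha$. Sum over $w$ and $j$. ∎

**Lemma 3.3.** *For $0<c\le1$ there is $\beta=\beta(d,c)>0$ with the following property. If $K$ has level $N$, $I$ is a $c$-sample and $t\ge1$, then*
$$\mathbf E\sup_AF_I(\partial_{tK}A)\le C(d,c,t)N^{-\beta}.$$

**Proof.** We may assume $K\neq\{0\}$.

*Step 1: one direction.* Write $\kappa_1(x)=\mathbf Ee^{\mathrm i\zeta x}$, where $\zeta$ has the Fejér density. Let $f_i$ be the characteristic function of $F_i$, and put $Z_J=\sum_{i\in J}Z_i$. Then
$$\chi_J(\theta):=\mathbf E\kappa_1(\theta\cdot Z_J)=\mathbf E\prod_{i\in J}|f_i(\zeta\theta)|^2,\qquad \chi(\theta)=\mathbf E\,e^{-\sum_i(1-|f_i(\zeta\theta)|^2)}.\tag{3.4}$$
Thus $\chi_J$ decreases in $J$. For a $c'$-sample $J$, Jensen's inequality gives $\mathbf E\chi_J(\theta)\le\chi(\theta)^{c'}$.

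For a positive integer $s$ we have $\kappa_1(x)=\sum_j\kappa_1(j/s)\kappa_1(sx-j)$. Since $Y$ has a nonnegative characteristic function, $\mathbf E\kappa_1(s\theta\cdot Y-j)\le\chi(s\theta)$. Hence $\chi(\theta)\le s\chi(s\theta)$. By (3.3), for each fixed $\varepsilon>0$,
$$\mathbf E\chi_J(\theta)\le C_\varepsilon N^{-c'}\quad\text{if }h_K(\theta)\ge\varepsilon.\tag{3.5}$$

*Step 2: all directions at once.* Let $\alpha_I=\sup\{\chi_I(\theta):h_K(\theta)\ge1/(4t)\}$. Given $I$, take independent $\frac12$-samples $J_0,\dots,J_d$ of $I$. Given these, take independent vectors $z_j$ distributed as $Z_{J_j}$. In Lemma 3.2 use $\varepsilon=1/(4t)$. Since $\chi_{J_j}\ge\chi_I$, some thin slab contains all the $z_j$ with probability at least $\mathbf E\alpha_I^{d+1}$.

Now condition on the pairs $(J_l,z_l)$, $l\ne j$, but not on $I$. The indices then belong to $J_j$ independently, each with probability at least $c'=c2^{-d-1}$. Since $\mathbf 1\{|x|\le1\}\le2\kappa_1(x/2)$, inequality (3.5) shows that every thin slab has conditional probability at most $CN^{-c'}$. Lemma 3.2 yields
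$$\mathbf E\alpha_I^{d+1}\le CN^{-c'}.\tag{3.6}$$

*Step 3: convex boundaries.* Fix $g=g(d)$ with $2^g>(g+1)^{2d}$, and write $K'=tK$. Suppose that all the points $x_\sigma=x+\frac12\sum_{l\le g}\sigma_lz_l$, $\sigma\in\{\pm1\}^g$, lie in $\partial_{K'}A$. We claim that $d+1$ of the $z_l$ lie in a slab $\{|\theta\cdot z|\le1\}$ with $h_{K'}(\theta)\ge\frac12$.

The convex hull of the points $x_\sigma$ lies in $A+K'$. It cannot contain any $x_\sigma+2K'$, since cancelling $K'$ would give $x_\sigma+K'\subset A$. By separation, for every $\sigma$ there is a $\theta$ with
$$\sum_{l:\ \sigma_l\theta\cdot z_l\le0}|\theta\cdot z_l|<2h_{K'}(\theta).$$
Normalize $h_{K'}(\theta)=\frac12$. If the claim fails, $\sigma$ differs in at most $d$ places from the sign pattern of $\theta$. This leaves at most $(g+1)^{2d}<2^g$ possibilities for $\sigma$, a contradiction.

Split $I$ uniformly at random into $I_1,\dots,I_g$, each a $(c/g)$-sample. Given these sets, apply (2.5) to the corresponding block sums. Then apply the claim, and Lemma 3.2 with $\varepsilon=1/(2t)$. We obtain
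$$\sup_AF_I(\partial_{tK}A)^{2^g}\le C\sum_{l\le g}\alpha_{I_l}.$$
Take expectations, and use Jensen's inequality and (3.6) with $c/g$ in place of $c$. ∎

The next lemma uses only (3.2). Put
$$\omega(y)=\sum_l\min\{1,(\theta_l\cdot y/\tau_l)^2\},$$
where a term with $\tau_l=0$ means $\mathbf 1\{\theta_l\cdot y\ne0\}$.

**Lemma 3.4.** *Assume (3.2). Then $\int\omega\,d\nu\le CN^2$. Moreover, there is an even subadditive Borel function $\gamma\ge0$, with $\int\gamma^2d\nu\le d\log N$, which has the following properties.*

*(i) The set $\{\gamma\le\frac12\}$ is covered by $(4N)^d$ or fewer translates of $\frac12K$.*

*(ii) Let $M\ge2$ and $r$ be integers with $M^r>(4N)^d$, and let $B\subset\{\gamma\le1/(2rM)\}$. There are $w_1,\dots,w_r\in B\cup\{0\}$ such that each $x\in B$ satisfies*
$$c_0x-\sum_ac_aw_a\in K\quad\text{for some integers }1\le c_0<M,\ |c_a|<M.$$

**Proof.** The first assertion follows from (2.2), letting $\tau\downarrow0$ if $\tau_l=0$.

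Fix $l$ and write $\tau=\tau_l$. Let $\nu'$ be the image of $\nu$ under $\theta_l$, and let $Y_s\sim\mathrm{CP}(s\nu')$. Put
$$a(s)=\mathbf E\kappa_\tau(Y_s),\qquad q_s(x)=\mathbf E\kappa_\tau(Y_s+x)/a(s).$$
The variable $Y_s$ is the difference of two independent copies of $Y_{s/2}$. Hence $\mathbf E\kappa_\tau(Y_s+x)$ is the inner product of $u\mapsto\mathbf P(u-\tau\le Y_{s/2}\le u)$ with its translate by $x$. The inner product is taken for Lebesgue measure if $\tau=1$, and for counting measure if $\tau=0$. Therefore $0\le q_s\le1$, and $\sqrt{1-q_s}$ is even and subadditive.

Since $-a'(s)/a(s)=\int(1-q_s)\,d\nu'$, the function $a$ decreases from $1$ to $a(1)\ge1/N$. For some $s\in[0,1]$ this integral is at most $\log N$. Put $\gamma_l=\sqrt{1-q_s}$ for this $s$.

If the points $x_j$ are more than $\tau$ apart, then $\sum_j\kappa_\tau(y+x_j)\le1$ for all $y$, so $\sum_jq_s(x_j)\le N$. Thus $\{\gamma_l\le\frac12\}$ contains at most $2N$ such points, and is covered by at most $4N$ closed intervals of length $\tau$. The function $\gamma(x)=\max_l\gamma_l(\theta_l\cdot x)$ satisfies (i) and the integral bound.

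For (ii), call a tuple in $B$ free if no nontrivial integer combination with coefficients of modulus less than $M$ lies in $K$. A free $r$-tuple would give $M^r$ points of $\{\gamma\le\frac12\}$ whose differences lie outside $K$, contradicting (i). Take a longest free tuple. Adjoining $x$ produces the required relation. Pad the tuple with zeros. ∎

**Lemma 3.5.** *Let $K$ have level $N$, let $\Phi$ be uniform on $K$, and let $I$ be a $c$-sample. Then $\rho(x)=\mathbf E\|(\delta_x-1)F_I\Phi\|$ satisfies $\int\rho^2d\nu\le Cc^{-1}\log^3N$.*

**Proof.** Put $Q_i=\frac12(1+\delta_{Z_i})$ and $Q_J=\prod_{i\in J}Q_i$. Since $F_i=\mathbf E[\delta_{X_i'}Q_i]$, Jensen's inequality gives
$$\int\rho^2d\nu\le\sum_i\mathbf E\|(\delta_{Z_i}-1)Q_{I\setminus\{i\}}\Phi\|^2=\frac1c\,\mathbf E\sum_{i\in I}\|(\delta_{Z_i}-1)Q_{I\setminus\{i\}}\Phi\|^2.\tag{3.7}$$
Apply Lemma 3.4 with $M=2$, $r=O(\log N)$ and $B=\{\gamma\le1/(4r)\}$. The terms with $Z_i\notin B$ contribute at most $4\nu(B^c)\le C\log^3N$ to the last expectation.

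Now fix $I$ and all the $Z_i$. Let $J=\{i\in I:Z_i\in B\}$ and $V=\sum_i\omega(Z_i)$. For $i\in J$ write
$$Z_i=\sum_ac_{ia}w_a+y_i,\qquad c_{ia}\in\{0,\pm1\},\quad y_i\in K,$$
with all $c_{ia}=0$ if $Z_i\in K$. Let $T=\sum_{i\in J}\varepsilon_iZ_i+\xi$, with independent fair bits $\varepsilon_i$ and independent $\xi\sim\Phi$. The vector $T$ is determined by two collections of variables:

- the $r$ integers $\sum_i\varepsilon_ic_{ia}$, each taking at most $V+1$ values;
- the variables $\theta_l\cdot(\sum_i\varepsilon_iy_i+\xi)$ with $\tau_l=1$, each of variance at most $V+1$.

Given $\varepsilon$, the latter are independent and uniform on intervals of length $2$. The normal law maximizes differential entropy for given variance, so
$$\mathrm I(\varepsilon;T)\le r\log(V+1)+\tfrac d2\log\big(2\pi e(V+1)\big).$$
By (2.3), the terms with $i\in J$ in (3.7) sum to at most $Cr\log(V+2)$. Since $\mathbf EV\le CN^2$, the lemma follows. ∎

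**Proof of Theorem 3.1.** Let $I$ be a $\frac1{20}$-sample, and let $H$ be an $m$-hybrid with exceptional index set $J$. Writing its other factors as mixtures gives
$$\|\mu H\|_*\le\mathbf E\|\mu F_{I\setminus J}\|_*\le(20/19)^m\,\mathbf E\|\mu F_I\|_*.$$
It therefore suffices to find, for each $m$, an even subadditive Borel function $\rho^{(m)}$ with $\rho^{(m)}(0)=0$ and
$$\mathbf E\Big\|F_I\prod_{l=1}^m(\delta_{x_l}-1)\Big\|_*\le C\prod_{l=1}^m\rho^{(m)}(x_l),\qquad \rho^{(m)}\le C_m,\qquad\int(\rho^{(m)})^2d\nu\le C_m^2\ell.\tag{3.8}$$
Indeed, $\rho=\sum_m2^{-m}\rho^{(m)}/C_m$ is then a gauge. Fix $m$, and split $I$ uniformly at random into $I_0,\dots,I_m$. Each is a $c$-sample, with $c=1/(20(m+1))$.

(a) Let $K_j$ have level $2\cdot8^{j/\beta}$, with $\beta$ from Lemma 3.3. Let $\Phi_j$ and $\rho_j$ be given by Lemma 3.5. Put $\Delta_0=1$ and $\Delta_j=\prod_{a=1}^j(1-\Phi_a^m)$. By (2.1) and Lemma 3.3,
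$$\mathbf E\|\Delta_jF_{I_0}\|_{\mathcal C}\le C2^j8^{-j}=C4^{-j}.$$
Insert the identity $1=\sum_{j=1}^J\Delta_{j-1}\Phi_j^m+\Delta_J$ on the left of (3.8). The contribution of $\Delta_J$ tends to zero. By (2.4), the $j$-th term contributes at most
$$\mathbf E\Big[\|\Delta_{j-1}F_{I_0}\|_{\mathcal C}\prod_{l=1}^m\|(\delta_{x_l}-1)\Phi_jF_{I_l}\|\Big]\le C4^{-j}\prod_{l=1}^m\rho_j(x_l).$$
Take $\rho^{(m)}=\sum_j4^{-j/m}\rho_j$. Since $\rho_j\le2$ and $\|\rho_j\|_{L^2(\nu)}\le Cj^{3/2}$, we obtain (3.8) with $\ell=1$.

(b) Take $\rho^{(m)}(x)=\mathbf E\|(\delta_x-1)F_{I_1}\|$. The product bound is (2.4). Use (3.7) with $\Phi=1$, and then (2.3). Given the sample and the $Z_i$, the lattice vector $\sum_{i\in I_1}\varepsilon_iZ_i$ has entropy at most $C\log(2+\sum_i|Z_i|^2)$. The expectation of this is at most $C\log(3+\sigma)$. ∎

## 4 Compound Poisson approximation and Poisson–Charlier expansions

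### 4.1 Preliminaries and results

Let $F_i=1+z_i$, where $z_i=p_i(V_i-1)$ and the laws $V_i$ are arbitrary. Put $p=\max_ip_i$ and $D=\mathrm{CP}(\sum_ip_iV_i)$. Define signed measures $a_r$ by
$$\prod_i(1+tz_i)e^{-tz_i}=\sum_{r\ge0}a_rt^r.$$
Thus $a_0=1$, $a_1=0$ and $a_2=-\frac12\sum_iz_i^2$. When $d=1$ and every $V_i=\delta_1$, the partial sums of $D\sum a_r$ are Poisson–Charlier measures.

**Theorem 4.1.** *If $p\le\frac12$, then for every integer $R\ge2$,*
$$\Big\|F_{[n]}-D\sum_{r<R}a_r\Big\|_{\mathcal C}\le C(d,R)\,p^{R/2}.$$
*In particular, $\|F_{[n]}-D\|_{\mathcal C}\le C(d)\,p$ for all $p$.*

The binomial law with large mean shows that the order $p$ cannot be improved. In the next statement, $A^\lambda$ is the $\lambda$-neighbourhood of $A$.

**Corollary 4.1.** *Let $F_i=(1-p_i)U_i+p_iV_i$, where $p_i\le p$ and $U_i$ is a centred law on the ball $\{|x|\le\tau\}$. Let $D=\mathrm{CP}(\sum_iF_i)$. For every Borel convex set $A$ and every $\lambda>0$,*
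$$F_{[n]}(A)\le D(A^\lambda)+C\big(p+e^{-\lambda/(C\tau)}\big),$$
*and the same holds with the two laws interchanged. Here $C=C(d)$.*

### 4.2 Proofs

**Proof of Theorem 4.1.** Take $\rho$ from Theorem 3.1(a), and put $\alpha_i=p_i\int\rho\,dV_i$. Since $\nu_i\ge\frac12p_i(V_i+\bar V_i)$,
$$\sum_i\alpha_i^2\le p\sum_ip_i\int\rho^2dV_i\le p.$$
For $0\le t\le1$ consider the laws $G_i(t)=(1+tz_i)e^{(1-t)z_i}$. Keeping only the terms of degree at most one in $V_i$ shows that $G_i(t)\ge\frac14F_i$. We have $G_i'(t)=-tz_i^2e^{(1-t)z_i}$. More generally, for $1\le j\le R$, the $j$-th derivative is $z_i^{\max(j,2)}$ times a measure of bounded norm.

Apply the Leibniz rule to $G(t)=\prod_iG_i(t)$. In every term of $G^{(R)}(t)$, the undifferentiated factors form an $R$-hybrid. Hence (3.1) gives
$$\|G^{(R)}(t)\|_{\mathcal C}\le C\sum_{l=1}^R\ \sum_{\substack{j_1+\dots+j_l=R\\ j_a\ge1}}\ \prod_{a=1}^l\sum_i\alpha_i^{\max(j_a,2)}\le Cp^{R/2}.$$
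Since $G(1)=F_{[n]}$ and $G(t)=D\sum a_rt^r$, Taylor's formula proves the expansion. The last assertion is the case $R=2$, and is trivial for $p>\frac12$. ∎

**Proof of Corollary 4.1.** We use Zaitsev's theorem [21]. If $Q$ is the law of a sum of independent centred vectors of length at most $\tau$, and $\mathcal N$ is the centred normal law with the same covariance, then
$$Q(B)\le\mathcal N(B^\lambda)+Ce^{-\lambda/(C\tau)}\tag{4.1}$$
for all Borel sets $B$, and likewise with $Q$ and $\mathcal N$ interchanged. By a passage to the limit, this also applies to $Q=\mathrm{CP}(\sum(1-p_i)U_i)$.

Let $\Sigma_i$ be the covariance of $U_i$, and let $\Sigma=\sum\Sigma_i$ have pseudoinverse $\Sigma^+$. If $0\le\Sigma'\le\Sigma$, simultaneous diagonalization gives
$$\|\mathcal N(\Sigma)-\mathcal N(\Sigma-\Sigma')\|\le C\operatorname{tr}(\Sigma^+\Sigma').\tag{4.2}$$
Let $J$ contain each $i$ independently with probability $p_i$, so that $F_{[n]}=\mathbf E[\prod_{i\in J}V_i\prod_{i\notin J}U_i]$. By (4.1), with $\lambda/2$, replace the second product by its normal law. Replace that law by $\mathcal N(\Sigma)$, at an expected cost of at most $Cp$ by (4.2). The result is $\mathcal N(\Sigma)\prod_i(1-p_i+p_iV_i)$.

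Since $A^{\lambda/2}$ is convex, Theorem 4.1 replaces this by $\mathcal N(\Sigma)\mathrm{CP}(\sum p_iV_i)$. Finally, (4.2) and (4.1) replace $\mathcal N(\Sigma)$ by $\mathrm{CP}(\sum(1-p_i)U_i)$. Each step can be reversed. ∎

## 5 Translated compound Poisson approximation of arbitrary sums

### 5.1 Preliminaries and results

**Theorem 5.1.** *For arbitrary laws $F_1,\dots,F_n$ on $\mathbb R^d$ and every $k\ge1$, there are a set $I$ of at most $k$ indices and a translated compound Poisson law $D$ such that*
$$\|F_{[n]}-F_ID\|_{\mathcal C}\le C(d)\,k^{-2/3}.$$
*Among summands with the same law, $I$ can be taken to contain all or none.*

For identically distributed summands, $k=n-1$ forces $I=\emptyset$, so Arak's theorem is a special case.

**Theorem 5.2.** *There is $c>0$ such that the following holds for all large integers $k$. Let $n=2k$, and let $F$ be the Bernoulli law with parameter $n^{-2/3}$. Then for every $0\le j\le k$ and every infinitely divisible law $D$ on $\mathbb R$,*
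$$\|F^n-F^jD\|_{\mathcal C}\ge cn^{-2/3}.$$

By projection onto an axis, the order in Theorem 5.1 is optimal in every dimension.

**Theorem 5.3.** *Let $k\ge2$ and $b>0$, and suppose that the summands take values in $\mathbb Z^d$, with $\mathbf E|S-\mathbf ES|^2\le k^b$. Then there are a set $I$ of at most $k$ indices and a translated compound Poisson law $D$ such that*
$$\|F_{[n]}-F_ID\|\le C(d,b)\,k^{-2/3}(\log k)^{5/3}.$$

Both upper bounds will be reduced to the following proposition.

**Proposition 5.1.** *Suppose that the family has a gauge $\rho$ of size $\ell\ge1$ for $\|\cdot\|_*$. Suppose also that $n\le k^b$, and that $\mathbf P(\theta_l\cdot Y=0)\ge k^{-b}$ for all members $\theta_l$ of some basis. If $k\ge k_0(d,b)$, there are a set $I$ and a translated compound Poisson law $D$ with*
$$|I|\le C\ell k,\qquad\|F_{[n]}-F_ID\|_*\le C\ell k^{-2/3},$$
*where $C=C(d,b)$. Among summands with the same law, $I$ contains all or none.*

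We approximate each summand by a compound Poisson law times a fractional shift, which is a signed measure. We then alter a bounded amount of jump intensity, so that the fractional shifts add up to a true translation. Matching moments by a translation and a few extra jumps goes back to Presman's treatment of the binomial law [17], and also underlies the approximating laws in [3, 15].

### 5.2 Proof of Proposition 5.1

Put $\eta=k^{-1/6}$. An integer $h=h(d,b)\ge4$ will be chosen at the end.

Write $\mu\prec a$ if $\mu$ is a finite sum of integrals
$$\int\mu_u\prod_{l=1}^m(\delta_{x_l(u)}-1)\,\pi(du),\qquad m\le C,$$
for which the corresponding integrals $\int\|\mu_u\|\prod_l\rho(x_l(u))\,\pi(du)$ sum to at most $Ca$. Such relations can be added and multiplied, and they survive multiplication by measures of bounded norm. By (3.1), $\mu\prec a$ implies $\|\mu H\|_*\le Ca$ for every $1$-hybrid $H$.

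All exponents below have bounded norm. Thus $e^\mu-e^{\mu'}$ is $\mu-\mu'$ times a measure of bounded norm, and $e^\mu-\sum_{j<m}\mu^j/j!$ is $\mu^m$ times such a measure.

Define the truncated logarithm
$$L(x)=\sum_{j=1}^{h-1}\frac{(-1)^{j-1}}j(\delta_x-1)^j.$$
The usual identities for the logarithm hold up to terms of degree at least $h$, so
$$L(x)\prec\rho(x),\qquad e^{L(x)}-\delta_x\prec\rho(x)^h,\qquad L(x+y)-L(x)-L(y)\prec(\rho(x)+\rho(y))^h.\tag{5.1}$$

**Lemma 5.1.** *Let $F=(1-p)P+pV$, where $P$ and $V$ are laws and $P$ has finite support in $\{\rho\le\eta\}$. Suppose that $p\le4\eta^4$ and $s:=\int\rho^2dF\le3\eta^6$. Let $U$ be $P$ conditioned on $\{\rho\le\eta^2\}$. There are a law $\pi$ on the support of $P$ and a measure $\Lambda\ge\frac18F\bar U$ of bounded mass such that*
$$F-\mathrm{CP}(\Lambda)\exp\Big(\int L\,d\pi\Big)\prec\eta^4s+\eta^h.$$

**Proof.** Write $\mu\equiv\mu'$ if $\mu-\mu'\prec\eta^4s+\eta^h$. Let $P=(1-q)U+qW$, with $W$ carried by $\{\eta^2<\rho\le\eta\}$. Then $q\le6\eta^2\le\frac18$. If $q=0$, all terms involving $W$ are omitted.

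For a law $Q$ on $\{\rho\le2\eta\}$, let $Q^{[3]}$ be its image under $x\mapsto3x$, and put
$$\Gamma(Q)=\tfrac14(Q\bar Q-1)+\tfrac1{24}(Q^{[3]}\bar Q^3-1),\qquad\mu_j=\int L^j\,dQ.$$
We claim that, up to terms $\prec\int\rho^4dQ+\eta^h$,
$$Q-1=\mu_1+\tfrac12\mu_2+\tfrac16\mu_3,\qquad \Gamma(Q)=\tfrac12(\mu_2-\mu_1^2)+\tfrac16(\mu_3-3\mu_1\mu_2+2\mu_1^3).\tag{5.2}$$
To see this, use (5.1) and expand the exponentials to third order. For independent copies $L_j$ of $L$ under $Q$, both $L_0-L_1$ and $3L_0-L_1-L_2-L_3$ have mean zero. Their second moments are $2$ and $12$ times the second central moment of $L$. Their third moments are $0$ and $24$ times its third central moment. This gives (5.2).

Let $m_U=\int L\,dU$, $m_W=\int L\,dW$ and $\xi(x)=L(x)-m_U$, so that $\xi(x)\prec\rho(x)+\sqrt s$. With $\varphi(z)=e^z-1-z$, put
$$a_\pm=\int\varphi(\pm\xi)\,dU,\qquad a_W=q\int\varphi(\xi)\,dW,\qquad g=q(m_W-m_U).$$
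Then $a_\pm,a_W\prec s$, and $g\prec\eta^{-2}s\le3\eta^4$. Consequently any product of two $a$'s, any product of an $a$ with $g$, and $g^3$ are all $\equiv0$. With $a=(1-q)a_++a_W$, we obtain
$$P\equiv e^{m_U}(1+g+a)\equiv\exp\big(m_U+g+a-\tfrac12g^2\big).\tag{5.3}$$

Put $J=W\bar U$. In the same way, and using (5.2) with $\int\rho^4dU\le C\eta^4s$,
$$U\bar U-1\equiv a_++a_-,\qquad q(J-1)\equiv g+a_W+qa_-,\qquad\Gamma(U)\equiv a_+.$$
Therefore
$$g+a\equiv\Gamma(U)-q(U\bar U-1)+q(J-1).\tag{5.4}$$
Next apply (5.2) to $J$. Here $q\mu_1-g\prec\eta^h$ and $q\int\rho^2dJ\le Cs$. Hence $q^2\mu_1\mu_2\equiv q^2\mu_1^3\equiv0$ and $q^2\int\rho^4dJ\le C\eta^4s$. It follows that
$$-\tfrac12g^2\equiv q^2\big[\Gamma(J)-(J-1)+m_W-m_U\big].\tag{5.5}$$

Finally, with $z=p(V\bar P-1)$ we have $F=P(1+z)+pV(1-P\bar P)$. The Cauchy–Schwarz inequality gives $z\prec\sqrt{ps}$. Also
$$1-P\bar P=\tfrac12\int(\delta_y-1)(\delta_{-y}-1)\,(P\bar P)(dy)\prec s.$$
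Thus $F\equiv Pe^z$. Combining this with (5.3)–(5.5) proves the lemma, with $\pi=(1-q^2)U+q^2W$ and
$$\Lambda=(\tfrac14-q)U\bar U+\tfrac1{24}U^{[3]}\bar U^3+(q-q^2)W\bar U+q^2\big(\tfrac14J\bar J+\tfrac1{24}J^{[3]}\bar J^3\big)+pV\bar P.$$
The inequality $\Lambda\ge\frac18F\bar U$ follows from $q\le\frac18$. ∎

**Lemma 5.2.** *Let $\lambda$ be a finite measure on a finite set, and let $y$ map this set into a space $E$ of dimension at most $r$. Suppose that $\lambda\{y\notin E'\}>r$ for every proper subspace $E'$. For each $e\in E$ there is a measure $0\le t\le2r^2\lambda$, with $\|t\|\le2r^2$, such that $e+\int y\,dt$ is an integer combination of linearly independent values of $y$.*

**Proof.** Assume $E\ne\{0\}$. Among signed measures with $|t|\le\lambda$ and $\|t\|\le1$, choose $t_1,\dots,t_{\dim E}$ so that the vectors $e_a=\int y\,dt_a$ have maximal absolute determinant. They form a basis, in which all coordinates of every such $\int y\,dt$ lie in $[-1,1]$.

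The set where a given coordinate of $y$ has modulus greater than $1$ therefore has $\lambda$-mass less than $1$. Otherwise we could normalize $\lambda$ on this set and attach the sign of the coordinate. By the hypothesis, the values of $y$ with all coordinates in $[-1,1]$ span $E$. Choose a basis among them. Every point of $E$ is within $r$, in each coordinate, of the lattice this basis generates. So for suitable $|\alpha_a|\le r$, the measure $t=\sum_a(r|t_a|+\alpha_at_a)$ has the required property. ∎

We now prove the proposition in four steps.

*Step 1: the exceptional summands.* Apply Lemma 3.4 with $N=k^b$, $K=\{0\}$, $M=\lceil\eta^{-1/2}\rceil$ and $r=r(d,b)$. Take
$$B=\{\gamma\le1/(2rM),\ \rho\le\eta\}.$$
This set is finite, and $\nu(B^c)\le CM^2\log k+\ell\eta^{-2}\le C\ell\eta^{-2}$.

Let $s_i=\int\rho^2d\nu_i$. Put $i$ into $I$ if $s_i>\eta^6$ or $\nu_i(B^c)>\eta^4$. There are at most $C\ell k$ such indices. For each other $i$, Markov's inequality provides a translate of $F_i$ satisfying
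$$\int\rho^2dF_i\le3s_i,\qquad F_i(B^c)\le3\eta^4.$$
We pass to these translates, since translations can be absorbed in $D$.

For each $x\in B$ fix a relation $c_0x=\sum c_aw_a$ from Lemma 3.4, and put $v(x)=(c_a/c_0)_{a\le r}\in\mathbb R^r$. Build up the two sides of the relation one term at a time. All partial sums have $\rho\le CM\eta$, so (5.1) gives
$$L(x)-\sum_av_a(x)L(w_a)\prec M(M\eta)^h\le C\epsilon,\qquad\text{where }\epsilon=\eta^{(h-1)/2}.\tag{5.6}$$

*Step 2: a well spanned subspace.* For a subspace $E\subset\mathbb R^r$, let $\phi_i(E)$ be the minimum, over cosets $e+E$, of $F_i\{x\in B:v(x)\notin e+E\}$. Choose $E$ to minimize
$$\sum_{i\notin I}\min\{\phi_i(E),\eta^4\}+33r^3\dim E.$$
Comparison with $\mathbb R^r$ shows that at most $33r^4\eta^{-4}$ indices $i\notin I$ have $\phi_i(E)\ge\eta^4$. Add them to $I$. This completes $I$, and equal laws have been treated equally. Number the remaining indices $1,\dots,n'$. By minimality,
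$$\sum_{i\le n'}\big(\phi_i(E')-\phi_i(E)\big)\ge33r^3\quad\text{for every subspace }E'\subsetneq E.\tag{5.7}$$

Let $B_i$ consist of the $x\in B$ for which $v(x)$ lies in a fixed best coset of $E$ for $F_i$. Then $F_i(B_i^c)\le4\eta^4$. Apply Lemma 5.1 with $P=F_i(\cdot\mid B_i)$, obtaining $U_i$, $\pi_i$ and $\Lambda_i$.

*Step 3: rounding the total shift.* On the disjoint union of the sets $B_i\times B_i$ define
$$\lambda=\frac1{32r^2}\sum_i(F_i|_{B_i})\otimes U_i,\qquad y(x,x')=v(x)-v(x')\in E.$$
For $x'\in B_i$ and $E'\subsetneq E$ we have
$$F_i\{x\in B_i:v(x)-v(x')\notin E'\}\ge\phi_i(E')-\phi_i(E).$$
So (5.7) gives the hypothesis of Lemma 5.2. Choose $x_i\in B_i$, and apply that lemma to $e=\sum_i(\int v\,d\pi_i-v(x_i))\in E$. Let $t_i$ be the part of $t$ on $B_i\times B_i$, and put
$$u_i=\int L\,d\pi_i+\int(L(x)-L(x'))\,dt_i,\qquad e_i=\int v\,d\pi_i+\int y\,dt_i,$$
$$G_i=\mathrm{CP}\Big(\Lambda_i+\int\big(\tfrac13\delta_{x'-x}+\tfrac16\delta_{2(x-x')}-\delta_{x-x'}\big)\,dt_i\Big).$$
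The measure inside the last bracket is at least $\frac1{16}F_i\bar U_i$. Hence $G_i$ is a law, and $G_i\ge\frac1{20}F_iR_i$ for some law $R_i$. The expansion
$$e^z-1=z+\tfrac13(e^{-z}-1)+\tfrac16(e^{2z}-1)+O(z^4),$$
applied to $z=L(x)-L(x')$, together with Lemma 5.1, gives
$$F_i-G_ie^{u_i}\prec\eta^4(s_i+\|t_i\|)+\eta^h.\tag{5.8}$$

By construction, $\sum_ie_i-\sum_iv(x_i)$ is an integer combination of linearly independent values of $y$. Each of these values has entries of modulus at most $2M$, with a common denominator at most $M^2$. Cramer's rule bounds the coefficients by $CnM^{3r+1}$. Therefore
$$\sum_ie_i\ \text{ is a sum of at most }k^{b'}\text{ terms }\pm v(x),\ x\in B,\tag{5.9}$$
where $b'=b'(d,b)\ge b$ does not depend on $h$.

*Step 4: replacing the summands.* For $e=(e^{(1)},\dots,e^{(r)})\in\mathbb R^r$ define the fractional shift
$$T(e)=\prod_a\delta_{\lfloor e^{(a)}\rfloor w_a}\exp\big((e^{(a)}-\lfloor e^{(a)}\rfloor)L(w_a)\big).$$
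Its norm is bounded uniformly in $e$. We claim that for every signed measure $\mu$ on $B$ of bounded norm,
$$T\Big(e+\int v\,d\mu\Big)-T(e)\exp\Big(\int L\,d\mu\Big)\prec\epsilon.\tag{5.10}$$
Put $f=\int v\,d\mu$ and $u=\int L\,d\mu$, and choose a positive integer $g$ with $|f|_\infty\le g\le CM$. Adding $f/g$ changes each integer part by at most one. So by (5.1) and (5.6), for every $e'$,
$$T(e'+f/g)-T(e')\exp(u/g)\prec\eta^h+\epsilon/g.$$
Telescoping the measures $T(e+jf/g)\exp((1-j/g)u)$, $0\le j\le g$, proves (5.10).

Now consider
$$H_j=F_I\prod_{i\le j}G_i\prod_{j<i\le n'}F_i\cdot T(e_1+\dots+e_j),\qquad0\le j\le n'.$$
We have $H_0=F_{[n]}$. By (5.8) and (5.10), $H_{j-1}-H_j$ is a $1$-hybrid times a measure $\prec\eta^4(s_j+\|t_j\|)+\epsilon$. Hence
$$\|H_0-H_{n'}\|_*\le C(\ell\eta^4+n\epsilon).$$
By (5.10) and (5.1), $T(e\pm v(x))-T(e)\delta_{\pm x}\prec\epsilon$ for $x\in B$. Thus (5.9) gives a point $a$ with $T(\sum e_i)-\delta_a\prec k^{b'}\epsilon$. For $D=\delta_a\prod_{i\le n'}G_i$ we conclude that
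$$\|F_{[n]}-F_ID\|_*\le C(\ell\eta^4+k^{b'}\epsilon).$$
Choose $h$ so that $k^{b'}\epsilon\le k^{-1}$. Since $\eta^4=k^{-2/3}$, the proposition follows. ∎

### 5.3 Proofs of the upper bounds

**Proof of Theorem 5.1.** It suffices to obtain $|I|\le Ck$ for large $k$, since we can then rescale $k$. Let $K$ have level $N=k^{1/\beta(d,1)}$. By Lemma 3.3,
$$\sup_AF_{[n]}(\partial_{3K}A)\le C/k.\tag{5.11}$$

We first reduce the number of summands. The weights $\omega_i=\mathbf E\omega(Z_i)$ sum to at most $CN^2$. Call $i$ light if $\omega_i\le k^{-2}$. Merge the light summands into groups of total weight at most $2k^{-2}$, all but one of weight at least $k^{-2}$. The new family has $n_1\le CN^2k^2$ members. By (3.4), merging can only increase $\chi$. It also increases $\mathbf P(\theta\cdot Y=0)=\lim_{s\to\infty}\chi(s\theta)$, so (3.2) remains true.

Next, for every $l$ with $\tau_l=1$, round the $\theta_l$-coordinate of each member down to a multiple of $1/n_1$. Every partial sum moves by an element of $K$.

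For the merged family, $Y$ has at most $2Nn_1$ jumps with probability at least $1-1/(2N)$. Rounding moves each coordinate of each jump by at most $1/n_1$. So after rounding, if $\tau_l=1$, the variable $\theta_l\cdot Y$ lies in $n_1^{-1}\mathbb Z\cap[-1-2N,1+2N]$ with probability at least $1/(2N)$. Its largest atom is at $0$, because it is the difference of two independent identically distributed variables.

The rounded family therefore satisfies the hypotheses of Proposition 5.1, with $b=b(d)$ and, by Theorem 3.1(a), $\ell=1$. The proposition keeps at most $Ck$ members and provides a law $D$. Let $I$ consist of the kept members that are not light groups.

The kept light groups have total weight at most $C/k$. Truncate their $Z_i$ to $K$ and apply Chebyshev's inequality. This shows that their symmetrized sum, before rounding, lies outside $K$ with probability at most $C/k$. So for some $a$, their sum lies in $a+K$ with probability at least $1-C/k$.

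Thus $F_I\delta_aD$ can be coupled with the approximating law of the proposition so that the difference lies in $2K$, except with probability $C/k$. Also, $S$ differs from the rounded sum by an element of $K$. Consequently, for every compact convex $A$,
$$F_{[n]}(A\ominus3K)-Ck^{-2/3}\le(F_I\delta_aD)(A)\le F_{[n]}(A+3K)+Ck^{-2/3}.$$
Now apply (5.11). Light summands are never kept, and other summands with equal laws are treated equally. ∎

**Proof of Theorem 5.3.** We may assume that $k$ is large. Each coordinate of $Y$ is integer valued, has variance at most $2k^b$, and has its largest atom at $0$. So (3.2) holds for the standard basis, with all $\tau_l=0$ and $N=Ck^{b/2}$. Merge the light summands as above; no rounding is needed.

By Theorem 3.1(b), the merged family has a gauge of size $\ell=O(\log k)$ for $\|\cdot\|$. Apply Proposition 5.1 with $k/(C\ell)$ in place of $k$. It keeps at most $k$ members, with error $O(\ell^{5/3}k^{-2/3})$. The sum of the kept light groups equals a constant except with probability $O(1/k)$, and we absorb this constant in $D$. ∎

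### 5.4 Proof of the lower bound

We show that an approximation which is too accurate would need an integer translation strictly between $0$ and $1$.

**Proof of Theorem 5.2.** Put $\sigma=n^{1/6}$. The Bernoulli parameter is $p=\sigma^{-4}$, and $np=\sigma^2$. Put $\delta=(n-j)p^2\in[\frac12\sigma^{-2},\sigma^{-2}]$. Suppose that $G=F^jD$ satisfies $\|F^n-G\|_{\mathcal C}\le\varepsilon:=c\sigma^{-4}$. We fix a small $c$ and let $k\to\infty$. The implied constants do not depend on $c$.

*The law $D$ is almost on the integers.* By Bernstein's inequality, $F^n$ has mass $o(\varepsilon)$ outside the window $|x-np|\le\sigma^{3/2}$. Comparing atoms in this window gives
$$D(\mathbb Z)=G(\mathbb Z)\ge1-O(\varepsilon\sigma^{3/2})=1-o(\delta).$$
So $|\widehat D(2\pi m)|\ge1-o(\delta)$ uniformly in $m\in\mathbb Z$. Hence $D$ has no normal component, and its Lévy measure satisfies $\int(1-\cos2\pi my)\,\Lambda(dy)=o(\delta)$ uniformly in $m$. Averaging over $m$ and using Fatou's lemma gives $\Lambda(\mathbb R\setminus\mathbb Z)=o(\delta)$. Thus $D=\delta_a\mathrm{CP}(\Lambda)$. Since $D(a+\mathbb Z)=1-o(1)$, the number $a$ is an integer.

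*A family of moment relations.* For $|t|\le1/\sigma$ write $\widehat G(t)/\widehat F(t)^n=e^{\psi(t)}$, where
$$\psi(t)=\mathrm iat+\int(e^{\mathrm ity}-1)\,\Lambda(dy)-(n-j)\log\big(1+p(e^{\mathrm it}-1)\big).$$
In this range $|\widehat F^n|$ is bounded below. Integration by parts over the window gives $e^\psi-1=O(\varepsilon\sigma^{1/2})$. Since $\psi$ is continuous and $\psi(0)=0$, it follows that $\psi=e^\psi-1+o(\varepsilon)$.

Let $\phi$ be supported in $[-1,1]$, with bounded $C^2$ norm. The characteristic function $f_*$ of $(S-np)/\sigma$ has bounded $C^2$ norm, and is bounded away from zero on $[-1,1]$. So $u\mapsto\int e^{\mathrm isu}\phi(s)f_*(s)^{-1}ds$ has derivative $O((1+u^2)^{-1})$, and hence variation $O(1)$. Integrating this function at $u=(x-np)/\sigma$ against $G-F^n$ yields
$$\int\phi(s)\psi(s/\sigma)\,ds=O(\varepsilon).$$
Put $f(y)=\int\phi(s)e^{\mathrm isy/\sigma}ds$, and suppose that $f(0)=f(1)=0$. Expanding the logarithm, with remainder $O(np^3\sigma^{-3})=o(\varepsilon)$, we get
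$$af'(0)+\int f\,d\Lambda+\tfrac12\delta f(2)=O(\varepsilon).\tag{5.12}$$

*The contradiction.* Fix a Schwartz function $w\ge0$ with $w(0)=1$ and Fourier transform supported in $[-1,1]$. Then (5.12) applies to $f(y)=\sigma^{-2r}(y(y-1))^rw(y/\sigma)$ for $r=1,2$. Put
$$A_r=\int(y(y-1))^rw(y/\sigma)\,\Lambda(dy).$$
The case $r=2$ gives $A_2=O(c)$. The case $r=1$ gives
$$a=A_1+\delta\big(1+O(c)+o(1)\big).$$
On the integers, $0\le y(y-1)\le(y(y-1))^2$. The contribution of $\mathbb R\setminus\mathbb Z$ to $A_1$ is at least $-o(\delta)$, because $y(y-1)\ge-\frac14$. It is at most $o(1)$ by the Cauchy–Schwarz inequality. Hence $-o(\delta)\le A_1\le O(c)+o(1)$.

For small $c$ and large $k$ we obtain $0<a<1$, which is impossible. ∎

## Summary

On convex sets, every sum of independent random vectors agrees, up to an error $C(d)k^{-2/3}$, with the sum of at most $k$ of its terms and an independent translated compound Poisson vector. This order is optimal. For rare summands no term needs to be kept: the error is $O(\max_ip_i)$, and expansions hold to every order. We have not optimized the dependence on $d$, and we do not claim that the logarithmic factor in Theorem 5.3 is necessary.
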